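\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\orb}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\cut}{\backslash\!\!\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Volume bounds for pseudo-Anosov flows]{Hyperbolic volume bounds the singular and boundary orbits of pseudo-Anosov flows}
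\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any pseudo-Anosov flow on a closed hyperbolic $3$--manifold $M$, we show that the geodesic lengths of the singular orbits, weighted by the number of prongs minus two, add up to at most $2\vol(M)$. We also show that every closed curve cut out by the invariant foliations on an almost transverse surface or finite depth foliation has geodesic length at most $6\vol(M)$, regardless of genus and depth. As consequences, the Huang--Taylor inequality between volume and curve graph distance holds without core complexity, and every fibered cone of $M$ is cut out by geodesics of length at most $6\vol(M)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A pseudo-Anosov flow $\phi$ on a closed oriented hyperbolic $3$--manifold $M$ singles out certain closed curves. The most obvious are its singular orbits. Others appear once we are given a closed surface $S$ that is almost transverse to $\phi$. Unless $S$ is a fiber, the stable and unstable foliations $\FF^{s/u}$ of $\phi$ meet $S$ in foliations with closed leaves, and these are homotopic to powers of closed orbits that miss $S$ \cite{CLR,Fen}. It is natural to ask where these curves sit in the hyperbolic geometry of $M$, and first of all how long they can be.

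Huang and Taylor \cite{HT1} showed that the closed leaves carry information about the volume and the short geodesics of $M$. Their theorems require the \emph{core complexity} of the cut manifold $M\cut S$ to be finite, and their error terms depend on it. In \cite{HT2} they construct depth one laminations from nonnegative cohomology classes, and so obtain a homological condition that makes the core complexity finite. Without such a condition their estimates do not apply.

\smallskip
Here we show that all of these curves are controlled by the volume of $M$ alone, with small universal constants. For a closed curve $\gamma$ in $M$, let $\ell(\gamma)$ be the length of the closed geodesic homotopic to it. For a singular orbit $\gamma$, let $p(\gamma)\ge 3$ be its number of stable prongs.

\begin{theorem}\label{thm:singular}
Every pseudo-Anosov flow on a closed oriented hyperbolic $3$--manifold $M$ satisfies
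\[
\sum_{\gamma\ \mathrm{singular}} \big(p(\gamma)-2\big)\,\ell(\gamma)\ \le\ 2\vol(M).
\]
\end{theorem}

This is a $3$--dimensional relative of the identity $\sum (p-2)=\mathrm{area}/\pi$ for a singular foliation of a closed hyperbolic surface. Passing to a finite cover multiplies both sides by the degree, so the linear dependence on volume cannot be improved.

The second theorem treats closed leaves. The bound does not involve the genus of the surface or the depth of the foliation.

\begin{theorem}\label{thm:leaves}
Let $\phi$ be a pseudo-Anosov flow on a closed oriented hyperbolic $3$--manifold $M$, and let $\FF$ be a closed surface or a finite depth foliation that is transverse to a dynamic blowup of $\phi$. If a simple closed curve $c$ lies both in a leaf of $\FF$ and in a stable or unstable leaf of the blowup, then $\ell(c)\le 6\vol(M)$.
\end{theorem}

Some dependence on $M$ is needed, since closed leaves can be arbitrarily long even though they stay near curves of bounded length in the curve graph; see the remark following the main theorems of \cite{HT1}.

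The same method applies to general laminations. We say that a lamination of $M$ has \emph{properly embedded lifts} if each leaf of its preimage in $\HH$ is properly embedded. This holds for essential laminations, and in particular for incompressible surfaces and taut foliations.

\begin{theorem}\label{thm:miss}
Let $\phi^\sharp$ be a dynamic blowup of a pseudo-Anosov flow on a closed oriented hyperbolic $3$--manifold $M$. Let $\LL$ be a nonempty lamination transverse to $\phi^\sharp$ with properly embedded lifts. If $\LL$ misses some orbit of $\phi^\sharp$, then it misses a closed orbit $\omega$ with $\ell(\omega)\le 6\vol(M)$.
\end{theorem}

All three theorems come from one observation. Each lift of a relevant orbit is the center of a tripod in the orbit space, and any three points are separated by at most one of the tripods being compared. This gives a bounded $2$--cocycle with values in $\ell^1$. Smoothing it produces a $3$--form on $M$ of norm at most $2$ whose integral is the total length of the orbits. For Theorems \ref{thm:leaves} and \ref{thm:miss} there is a further difficulty: tripods from different complementary regions of the lifted lamination cross each other, and a small ball can meet arbitrarily many regions. We resolve this in Section \ref{sec:free} with a cocycle that takes into account whole leaves of the lamination.

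\begin{remark}[Connections to the literature]
L.~Q.~Li \cite{Li} recently proved that a closed atoroidal $3$--manifold contains only finitely many links of singular orbits up to isotopy, and deduced that their lengths are bounded in terms of the manifold. That bound comes from Gabai's Kneser normal form \cite{Gab} and is not effective. Theorem \ref{thm:singular} makes the length bound explicit and uniform over all $M$, though it says nothing about isotopy classes.

Counting tripods by triangles is the idea behind Kneser--Haken finiteness. It also underlies the volume bounds for guts of laminations due to Agol and Kuessner \cite{Kue}, which measure Euler characteristic and so do not see the cores of solid tori. Our smoothing of cocycles follows Gromov's smoothing and Thurston's smearing \cite{Gro,Thu}. The comparisons between Thurston and harmonic norms in \cite{BSV,BD} can be viewed as signed analogues of Theorem \ref{thm:singular}. Free half-leaves, which we use in Section \ref{sec:free}, come from the theory of boundary points of hyperbolic sets \cite{NP,BL}.
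\end{remark}

\subsection*{Applications}
\subsubsection*{Removing core complexity}
Let $S$ be connected and not a fiber, and let $c^{s}$ and $c^u$ be the multicurves of closed leaves of $\FF^{s}\cap S$ and $\FF^u\cap S$. We write $d_S$ for distance in the curve graph of $S$, and $d_Y$ for the projection distance in a subsurface $Y$.

\begin{theorem}\label{thm:curves}
Let $\phi$ be a pseudo-Anosov flow on a closed oriented hyperbolic $3$--manifold $M$, and let $S$ be a closed connected almost transverse surface that is not a fiber. There is a constant $k$ depending only on $\chi(S)$ such that the following hold.
\begin{enumerate}
\item $d_S(c^s,c^u)\le k\vol(M)$.
\item $d_S(c^s,c^u)\le k\big(\ell(\delta)+\log(2+\vol(M))\big)$ for every closed geodesic $\delta$ that cannot be homotoped off $S$.
\end{enumerate}
Moreover, for each $\epsilon>0$ there is a constant $K$ depending only on $\epsilon$ and $\chi(S)$ such that:
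\begin{enumerate}
\setcounter{enumi}{2}
\item If $Y\subset S$ is a proper essential subsurface with $\ell(\partial Y)>\epsilon$, then $d_Y(c^s,c^u)\le K\log(2+\vol(M))$ when $Y$ is not an annulus, and $d_Y(c^s,c^u)\le K\vol(M)$ when it is.
\end{enumerate}
\end{theorem}

Item (1) is the volume inequality of \cite{HT1} with both the finiteness hypothesis and the core complexity error removed. Items (2) and (3) extend the circumference and short curve theorems of \cite{HT1} to every almost transverse surface, at the price of an error in terms of volume. We do not know whether that error is necessary.

\subsubsection*{Fibered cones and foliation cones}
Following \cite{HT2}, a class in $H^1(M\cut S;\R)$ is \emph{positive} if it is positive on all closed orbits contained in $M\cut S$. When such classes exist they form a foliation cone \cite[Theorem 1.6]{HT2}. Theorem \ref{thm:miss} shows that the facets of this cone come from short orbits. It does the same for the fibered cones of the Thurston norm, where the statement does not mention flows.

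\begin{corollary}\label{cor:cones}
Let $M$ be a closed oriented hyperbolic $3$--manifold.
\begin{enumerate}
\item Each open fibered cone in $H^1(M;\R)$ is the set of classes that are positive on some finite collection of oriented closed geodesics of length at most $6\vol(M)$.
\item Let $S$ be a closed surface almost transverse to a pseudo-Anosov flow on $M$, and suppose that $H^1(M\cut S;\R)$ contains a positive class. Then a class is positive if and only if it is positive on the closed orbits $\omega\subset M\cut S$ with $\ell(\omega)\le 6\vol(M)$.
\end{enumerate}
\end{corollary}

\section{Background}

Throughout, $M$ is a closed oriented hyperbolic $3$--manifold, $G=\pi_1(M)$ acts on $\wt M=\HH$, and $\phi$ is a pseudo-Anosov flow on $M$. For $g\in G$ we write $\ell(g)$ for its translation length.

\subsection{Orbit spaces and blowups}\label{sec:orbit}
See \cite{BM,FM} for the facts in this subsection about pseudo-Anosov flows, and \cite{LMT} for those about blowups. Since $M$ is atoroidal, $\phi$ is transitive \cite{Mos2}. Hence closed orbits are dense, and so is every stable or unstable leaf.

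The orbit space $\orb$ of the lifted flow is a plane, and the projection $\Theta\colon\HH\to\orb$ is a $G$--equivariant line bundle. We orient $\orb$ so that its orientation followed by the flow direction is the orientation of $M$. This orientation is $G$--invariant. The foliations $\FF^{s/u}$ project to singular foliations $\orb^{s/u}$. Each leaf is a properly embedded line, or a union of $p\ge3$ properly embedded rays from a singular point. A stable leaf and an unstable leaf meet at most once.

A point of $\orb$ is \emph{periodic} if it is the image of a lift of a closed orbit. Its stabilizer is then infinite cyclic, and its $G$--orbit is closed and discrete. A leaf with nontrivial stabilizer contains exactly one periodic point. The components of the complement of this point in the leaf are \emph{half-leaves}. The stabilizer of a half-leaf is infinite cyclic and acts freely on it. We also call the corresponding open annulus in $M$ a half-leaf. For such an annulus $A$, we let $\ell(A)$ be the geodesic length of its core.

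A \emph{box} is a compact product rectangle in $\orb$, or the usual neighborhood of a $p$--pronged singular point made of $2p$ such rectangles. Each point of $\orb$ lies in the interior of a box. A box $U$ has the following two properties.
\begin{itemize}
\item[(B1)] Each leaf meets $U$ in a connected set.
\item[(B2)] If a stable leaf and an unstable leaf both meet $U$, then they can only intersect inside $U$.
\end{itemize}
Both hold because two transverse leaves meet at most once. For (B2) in a singular box, note also that disjoint stable and unstable plaques lie in disjoint sectors at the singular point.

\smallskip
A \emph{dynamic blowup} $\phi^\sharp$ of $\phi$ replaces some singular orbits, possibly none, by invariant complexes of annuli. An object is \emph{almost transverse} to $\phi$ if it is transverse to some blowup after an isotopy. There is a blowdown map $M\to M$, homotopic to the identity, that collapses each complex to its singular orbit and is an orbit equivalence elsewhere. Let $b\colon\HH\to\HH$ be its equivariant lift, and set
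\[
q=\Theta\circ b\colon \HH\to\orb.
\]
The preimage under $q$ of a nonsingular point is a single orbit of the lifted blowup. We use $b$ to identify the regular leaves of the two flows.

The orbits in a lifted leaf of $\phi^\sharp$ form a tree with finitely many ends. If the leaf has nontrivial stabilizer, this tree contains finitely many periodic points, and the complementary components are again called half-leaves. Suppose the leaf blows down to the leaf of a singular orbit $\gamma$ with $p$ prongs. The $p$th power of a generator of its stabilizer fixes all ends of the tree, and hence all periodic points and half-leaves. So if $c$ is a closed orbit or the core of a half-leaf in this leaf, then
\begin{equation}\label{eq:prongs}
\ell(c)\le p\,\ell(\gamma)\le 3(p-2)\,\ell(\gamma).
\end{equation}

\begin{lemma}\label{lem:core}
Let $c$ be a simple closed curve in a stable or unstable leaf of $\phi^\sharp$ that is transverse to the flow within that leaf. Then $c$ is a core of a half-leaf, and it meets every orbit of that half-leaf.
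\end{lemma}

\begin{proof}
A lift $\wt c$ projects locally injectively, and hence injectively, to the tree of orbits of its leaf. So $\wt c$ is a line, and its stabilizer $\langle g\rangle$ acts freely on its image. The image therefore avoids the finite set of periodic points and lies in a half-leaf $r$. Since $g$ acts freely on $r$ and preserves the image, the image is all of $r$.

Let $g_0$ generate $\Stab(r)$. The translates $g_0^n\wt c$ are sections over $r$ that are pairwise equal or disjoint, so they are ordered by the flow direction. This order is preserved by $g_0$, and a power of $g_0$ preserves $\wt c$. Hence $g_0\wt c=\wt c$, and $c$ is a core.
\end{proof}

\subsection{Transverse laminations}\label{sec:walls}
Let $\LL$ be a lamination transverse to $\phi^\sharp$ with properly embedded lifts, and let $\wt\LL$ be its preimage in $\HH$. Each leaf of $\wt\LL$ separates $\HH$, and the flow crosses it from one fixed side to the other. Thus an orbit meets a leaf at most once.

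A \emph{piece} is a component $N$ of $\HH\ssm\wt\LL$. An orbit segment with both endpoints in $N$ cannot cross a leaf, so $N$ meets each flow box in at most one slab. It follows that the frontier of $N$ is a union of leaves, each having a one-sided neighborhood in $N$. These leaves are the \emph{walls} of $N$. A wall is an \emph{exit} or an \emph{entrance} according to whether the flow leaves or enters $N$ through it. For a wall $W$, let $H_N(W)$ be the closed side of $W$ that does not contain $N$. We use the following facts.
\begin{itemize}
\item[(W1)] The complement of $N$ is the disjoint union of the sets $H_N(W)$, and $N\cup H_N(W)$ is a neighborhood of $H_N(W)$.
\item[(W2)] Distinct pieces $N,N'$ have walls $W,W'$ with $H_N(W)\cup H_{N'}(W')=\HH$.
\item[(W3)] For all small $\epsilon$, if a leaf $W$ meets a closed ball $B$ of radius $\epsilon$, then $q(B)\subset q(W)$.
\end{itemize}
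For (W1), follow a path from a given point to its first intersection with the closure of $N$. For (W2), choose the walls so that $N'\subset H_N(W)$ and $N\subset H_{N'}(W')$. Then the complement of $H_N(W)$ is connected, contains $N$, and misses $W'$. Finally, (W3) follows by covering $M$ with finitely many flow boxes in which the plaques of $\LL$ are full cross sections.

\section{From bounded cocycles to lengths}\label{sec:cocycles}

In this section we turn families of bounded cocycles into length estimates, and prove Theorem \ref{thm:singular}.

\subsection{Smoothing}
By a \emph{cocycle} we mean a function on $(\HH)^3$ of the form
\[
w(y_0,y_1,y_2)=e\big(\theta(y_0),\theta(y_1),\theta(y_2)\big),
\]
where $\theta$ is a Borel map from $\HH$ to a finite set of \emph{colors}, and $e$ is an alternating real $2$--cocycle on that set. A \emph{kernel} is a smooth function $\kappa(x,y)\ge0$ that depends only on $d(x,y)$ and satisfies $\int\kappa(x,y)\,dy=1$. We use only two kernels and their convex combinations. One is a kernel $\kappa_\epsilon$ supported where $d(x,y)<\epsilon$. The other is
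\[
\kappa_*(x,y)=\mathrm{const}\cdot(\cosh d(x,y))^{-s},\qquad s=2.05,
\]
which is integrable because $s>2$. Each derivative of $\kappa_*$ in $x$ is bounded by a multiple of $\kappa_*$.

A cocycle $w$ and a kernel $\kappa$ determine a smooth $2$--form on $\HH$:
\begin{equation}\label{eq:form}
\Omega(w,\kappa)_x=\iiint w(y_0,y_1,y_2)\;\kappa(x,y_0)\;d_x\kappa(x,y_1)\wedge d_x\kappa(x,y_2)\;dy_0\,dy_1\,dy_2.
\end{equation}
Let $f_i(x)=\int_{\theta^{-1}(i)}\kappa(x,y)\,dy$, and fix a color $o$. The cocycle identity, together with $\sum f_i=1$ and $\sum df_i=0$, gives
\begin{equation}\label{eq:closed}
\Omega(w,\kappa)=\sum_{i,j}e(o,i,j)\,df_i\wedge df_j .
\end{equation}
In particular, this form is closed.

For nontrivial $g\in G$, let $h_g\colon\HH\to\R$ be the nearest point projection to the axis of $g$, followed by an arclength coordinate that increases in the direction of translation. Then $h_g$ is smooth, $|dh_g|\le1$, and $h_g\circ g=h_g+\ell(g)$. The level sets of $h_g$ are planes. We orient them so that their orientation followed by $\nabla h_g$ is that of $\HH$.

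\begin{proposition}\label{prop:smooth}
Let $Z$ be a $G$--set with finitely many orbits and infinite cyclic stabilizers. Choose generators $g_z$ of the stabilizers so that $g_{az}=ag_za^{-1}$. Let $(w_z)_{z\in Z}$ be cocycles with $w_{az}(ay_0,ay_1,ay_2)=w_z(y_0,y_1,y_2)$ almost everywhere, for all $a\in G$. Suppose that
\begin{enumerate}
\item $\sum_{z\in Z}|w_z|\le1$ almost everywhere, and
\item for some $\epsilon$, each form $\Omega(w_z,\kappa_\epsilon)$ is supported within bounded distance of the axis of $g_z$, and has integral $n_z$ over a level plane of $h_{g_z}$.
\end{enumerate}
Then $\sum_{z\in G\backslash Z}n_z\,\ell(g_z)\le2\vol(M)$.
\end{proposition}

\begin{proof}
For a kernel $\kappa$, set
\[
\nu(\kappa)=\sum_{z\in Z}\Omega(w_z,\kappa)\wedge dh_{g_z}.
\]
By (1) and \eqref{eq:form}, the norms of the terms add up to at most $(\int|d_x\kappa|\,dy)^2$. So $\nu(\kappa)$ is a bounded measurable $3$--form. It is $G$--invariant, and thus descends to $M$.

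We first compute its integral for the small kernel. The form $\Omega(w_z,\kappa_\epsilon)$ is closed and has compact support in $\HH/\langle g_z\rangle$, so it has the same integral $n_z$ over every level plane. Unfolding the sum gives
\[
\int_M\nu(\kappa_\epsilon)=\sum_{z\in G\backslash Z}\ \int_{\HH/\langle g_z\rangle}\Omega(w_z,\kappa_\epsilon)\wedge dh_{g_z}=\sum_{z\in G\backslash Z}n_z\,\ell(g_z).
\]

Next we show that $\nu(\kappa_*)$ has the same integral. Let $\beta\colon\R\to[0,1]$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Apply \eqref{eq:form} to $(1-\beta(t))\kappa_\epsilon+\beta(t)\kappa_*$, now differentiating in $(x,t)\in\HH\times\R$. By \eqref{eq:closed} this gives closed forms on $\HH\times\R$. Wedge them with $dh_{g_z}$ and sum over $z$. As before, the sum converges absolutely and boundedly, so it defines a weakly closed $3$--form $\hat\nu$ on $M\times\R$. This form is the pullback of $\nu(\kappa_\epsilon)$ for $t\le0$ and of $\nu(\kappa_*)$ for $t\ge1$. If $\rho(t)$ is a compactly supported function equal to $1$ on $[0,1]$, then $\int d\rho\wedge\hat\nu=0$. This says that $\int_M\nu(\kappa_\epsilon)=\int_M\nu(\kappa_*)$.

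It remains to show that $|\nu(\kappa_*)|\le2$ pointwise. Fix $x$, and let $y_0,y_1,y_2$ be independent random points with density $\kappa_*(x,\cdot)$. The covectors $v_i=d_x\log\kappa_*(x,y_i)$ are independent, have a rotation invariant law, and satisfy $|v_i|\le s$. Put
\[
V=v_0\wedge v_1+v_1\wedge v_2+v_2\wedge v_0.
\]
Since $w_z$ is invariant under cyclic permutations,
\[
\Omega(w_z,\kappa_*)_x=\mathbb E\,[w_z(y_0,y_1,y_2)\,v_1\wedge v_2]=\tfrac13\,\mathbb E\,[w_z(y_0,y_1,y_2)\,V].
\]
The $v_i$ have mean zero, so the three summands of $V$ are orthogonal in $L^2$. The squared sine of the angle between two independent directions in $\R^3$ has mean $2/3$. Hence $\mathbb E|V|^2\le3\cdot\frac23s^4$. By (1),
\[
|\nu(\kappa_*)_x|\le\sum_z|\Omega(w_z,\kappa_*)_x|\le\tfrac13\,\mathbb E|V|\le\tfrac{\sqrt2}{3}s^2<2 .\qedhere
\]
\end{proof}

\subsection{Tripods}
A \emph{tripod} $T$ consists of a periodic point $z\in\orb$, called its center, and three half-leaves at $z$. We allow two kinds. Either $z$ is singular and all three half-leaves are stable, or $z$ is regular, two are stable, and one is unstable.

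A tripod cuts $\orb$ into three open sectors. We fix a Borel partition $\orb=P_0\sqcup P_1\sqcup P_2$ into \emph{parts}, numbered counterclockwise, where each part lies between one open sector and its closure. Color $y\in\HH$ by the part containing $q(y)$. Let $w_T$ be the resulting orientation cocycle. It equals $1$ on triples colored $(0,1,2)$, and $0$ on triples with a repeated color.

Let $g$ be a nontrivial element fixing $z$ that translates the orbit $\Theta^{-1}(z)$ forward. Let $K_\epsilon$ be the set of $x\in\HH$ such that $q(\overline B(x,\epsilon))$ meets the closures of all three parts. Then $w_T$ vanishes on triples in $\overline B(x,\epsilon)$ for $x\notin K_\epsilon$. So $\Omega(w_T,\kappa_\epsilon)$ is supported in the closed set $K_\epsilon$.

\begin{lemma}\label{lem:tripod}
Given $\delta>0$, the following holds for all small $\epsilon$. The set $K_\epsilon$ lies in the $\delta$--neighborhood of $q^{-1}(z)$ and within bounded distance of the axis of $g$, and $\Omega(w_T,\kappa_\epsilon)$ has integral $1$ over a level plane of $h_g$.
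\end{lemma}

\begin{proof}
Suppose a box $U$ meets the closures of all three parts. Being connected, it meets at least two of the three closed rays of $T$. Then $z\in U$, by (B1) if both rays are stable and by (B2) otherwise.

Let $D\subset\HH$ be a compact set whose translates cover. Choose $\epsilon_0$ and finitely many boxes so that $q(\overline B(x,\epsilon_0))$ lies in one of these boxes for each $x\in D$. If $aD$ meets $K_{\epsilon_0}$, then $a^{-1}z$ lies in one of the boxes. Since the orbit of $z$ is closed and discrete, $a$ lies in one of finitely many cosets of $\Stab(z)$. So $K_{\epsilon_0}$ is within bounded distance of the axis of $g$. The sets $K_\epsilon$ are closed and invariant under a power of $g$, and they decrease to $q^{-1}(z)$ as $\epsilon\to0$. Compactness of the quotient now gives the first assertion.

Let $\Delta$ be the standard $2$--simplex with vertices $e_0,e_1,e_2$, and let $F=(f_0,f_1,f_2)\colon\HH\to\Delta$. By \eqref{eq:closed},
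\[
\Omega(w_T,\kappa_\epsilon)=2\,df_1\wedge df_2,
\]
which is the pullback under $F$ of the area form of total mass $1$. Let $C$ be a large circle in a level plane, centered on the axis. Then $F(C)\subset\partial\Delta$, and the integral we want is the degree of $F\colon C\to\partial\Delta$.

The orbit $\Theta^{-1}(z)$ stays near the axis and runs in the same direction, so it links $C$ once positively. Since $b$ moves points a bounded distance, $q(C)$ winds once counterclockwise around $z$. Choose a degree one map $\alpha\colon\orb\ssm\{z\}\to\partial\Delta$ as follows. It sends the three rays to the midpoints of the corresponding edges, and it sends the $i$th open sector into the open arc $J_i$ between the two midpoints adjacent to $e_i$.

For $x\in C$, the set $q(\overline B(x,\epsilon))$ misses the closure of some part $P_i$. Then $F(x)$ lies on the edge opposite $e_i$, while $\alpha(q(x))\notin\overline{J_i}$. Regarding $\partial\Delta$ as a round circle, $\overline{J_i}$ is exactly the antipodal image of that edge. So $F$ and $\alpha\circ q$ are never antipodal on $C$, and they have the same degree, namely $1$.
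\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Here $q=\Theta$. After conjugating $\phi$ by a homeomorphism isotopic to the identity, we may assume that the singular orbits are smooth, and so have measure zero. Let $Z\subset\orb$ be the set of singular points. For $z\in Z$, let $g_z$ be the generator of $\Stab(z)$ that translates forward.

The stable leaf of $z$ cuts $\orb$ into sectors $V_1,\dots,V_p$, numbered counterclockwise. Add each prong to the sector that follows it, and add $z$ to any sector. Color $y\in\HH$ by the sector containing $q(y)$. Let $w_z$ be $\pm1$ on triples with three distinct colors, according to their cyclic order, and $0$ on other triples. Off the singular orbits, this family is $G$--equivariant.

Let $z\neq z'$ be points of $Z$. Their stable leaves are disjoint. Let $E$ be the open sector at $z$ that contains the leaf of $z'$, and define $E'$ symmetrically. The set $\orb\ssm E$ is connected, contains $z$, and misses the leaf of $z'$. Hence $\orb=E\cup E'$. Among any three points, two lie in $E$ or two lie in $E'$. So $w_z$ and $w_{z'}$ are never both nonzero on the same triple, and $\sum_z|w_z|\le1$.

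For $2\le j\le p-1$, let $T_j$ be the tripod at $z$ with parts
\[
V_1\cup\dots\cup V_{j-1},\qquad V_j,\qquad V_{j+1}\cup\dots\cup V_p.
\]
A triple with colors $i_0<i_1<i_2$ is separated by $T_j$ exactly when $j=i_1$. Thus $w_z=\sum_jw_{T_j}$. By Lemma \ref{lem:tripod}, hypothesis (2) of Proposition \ref{prop:smooth} holds with $n_z=p-2$, and the theorem follows.
\end{proof}

\section{Free half-leaves and proofs of the main theorems}\label{sec:free}

Let $\LL$ be a lamination transverse to a blowup $\phi^\sharp$, with properly embedded lifts. Let $\gamma$ be a closed orbit that is disjoint from $\LL$ and blows down to a regular orbit. We call a half-leaf of $\gamma$ \emph{free} if each of its orbits meets $\LL$. Theorems \ref{thm:leaves} and \ref{thm:miss} will follow from the next result.

\begin{theorem}\label{thm:free}
The sum of $\ell(A)$ over all free unstable half-leaves $A$ is at most $2\vol(M)$. The same holds for free stable half-leaves.
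\end{theorem}

By reversing the flow, it suffices to treat the unstable case. It also suffices to bound the sum over a finite collection of free half-leaves. Fix such a collection, and let $Z$ be the $G$--set of half-leaves in $\orb$ that they determine. For $r\in Z$, let $g_r$ be the forward generator of $\Stab(r)$.

\subsection{The tripod of a free half-leaf}
Let $r\in Z$ be based at the periodic point $z$. The orbit $q^{-1}(z)$ lies in a piece, which we call the \emph{home} of $r$. Since its image in $M$ is compact and misses $\LL$, a uniform neighborhood of $q^{-1}(z)$ lies in the home as well.

Let $T_r$ be the tripod formed by $r$ and the stable leaf $\orb^s(z)$. We choose its parts equivariantly. The part $P_0$ is the closed half-plane bounded by $\orb^s(z)$ that does not contain $r$. The parts $P_1$ and $P_2$ are the two open quadrants adjacent to $r$, with $r$ added to $P_1$.

\begin{lemma}\label{lem:unlinked}
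Let $r\in Z$ have home $N$.
\begin{enumerate}
\item For each wall $W$ of $N$, the set $q(W)$ misses some part of $T_r$.
\item If $r'\in Z\ssm\{r\}$ also has home $N$, then there are parts $E$ of $T_r$ and $E'$ of $T_{r'}$ with $E\cup E'=\orb$.
\end{enumerate}
\end{lemma}

\begin{proof}
Orbits over $\orb^s(z)$ lie in $N$ for all large positive times, so they cross no exit of $N$. Hence, if $W$ is an exit, the connected set $q(W)$ lies on one side of $\orb^s(z)$, and so misses $P_0$ or $P_1$. Likewise, orbits over $\orb^u(z)$ lie in $N$ for all large negative times, so they cross no entrance. If $W$ is an entrance, then $q(W)$ lies on one side of $\orb^u(z)$, and so misses $P_1$ or $P_2$. This proves (1).

For (2), let $z'$ be the base point of $r'$. If $z=z'$, the two closed half-planes cover $\orb$. Otherwise we claim that the two tripods are disjoint. Their stable leaves are distinct, as are their unstable leaves, because a leaf contains at most one periodic point. Every orbit over $r$ starts out in $N$ and meets $\wt\LL$, so it crosses an exit of $N$. No orbit over $\orb^s(z')$ does so. Hence $r$ misses $\orb^s(z')$, and by symmetry $r'$ misses $\orb^s(z)$. This proves the claim. Each tripod now lies in one open sector of the other, and these two sectors cover $\orb$ as in the proof of Theorem \ref{thm:singular}.
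\end{proof}

\subsection{A cocycle on the hexagon}
Tripods with different homes can cross, so the cocycles $w_{T_r}$ need not be summable. We replace them by cocycles that cannot distinguish points lying beyond the same wall.

For a piece $N$ and a point $y\in\HH$, use (W1) to define
\[
U_N(y)=\begin{cases}\{q(y)\},& y\in N,\\ q(W),& y\in H_N(W).\end{cases}
\]
If $r$ has home $N$, let $\theta_r(y)\subset\Z/3$ be the set of indices of the parts of $T_r$ that meet $U_N(y)$. By Lemma \ref{lem:unlinked}(1), this is a nonempty proper subset. We arrange the six such subsets in a hexagon, identified with $\Z/6$ by $\{i\}\mapsto2i$ and $\{i,i+1\}\mapsto2i+1$.

For $u,v\in\Z/6$, let $\lambda(u,v)\in\{-2,\dots,2\}$ represent $v-u$ when $v-u\ne3$, and let $\lambda(u,v)=0$ when $v-u=3$. Then
\[
e(u_0,u_1,u_2)=\tfrac16\big(\lambda(u_0,u_1)+\lambda(u_1,u_2)+\lambda(u_2,u_0)\big)
\]
is an alternating cocycle. It vanishes on triples with a repeated entry. Up to symmetries of the hexagon there are three sets of three distinct vertices, and their values are
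\begin{equation}\label{eq:values}
e(0,1,2)=0,\qquad e(0,1,3)=\tfrac12,\qquad e(0,2,4)=1 .
\end{equation}
In particular, $e$ vanishes on three subsets that all contain a given index, and on three subsets that all omit a given index. In either case the subsets lie among three consecutive vertices.

Let $w_r$ be the cocycle determined by $\theta_r$ and $e$. The family $(w_r)_{r\in Z}$ is $G$--equivariant.

\begin{lemma}\label{lem:summable}
For all $y_0,y_1,y_2\in\HH$, we have $\sum_{r\in Z}|w_r(y_0,y_1,y_2)|\le1$.
\end{lemma}

\begin{proof}
Call $r$ \emph{active} if its term is nonzero. If $r$ is active and has home $N$, then no two of the $y_i$ lie in the same set $H_N(W)$. By (W2), at most one piece has this property. So all active half-leaves have the same home $N$. Write $U_i=U_N(y_i)$.

Since $|e|\le1$, we may assume that there are distinct active half-leaves $r$ and $r'$. Let $E$ and $E'$ be the parts given by Lemma \ref{lem:unlinked}(2). The three sets $U_i$ do not all meet $E$, since $r$ is active. So one of them is contained in $E'$. Similarly, one of them misses $E'$ and is contained in $E$. These are different sets, because the first misses $E$. Denote them by $U_{j'}\subset E'$ and $U_j\subset E$, and let $U_m$ be the third.

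The colors $\theta_{r'}(y_m)$ and $\theta_{r'}(y_{j'})$ are different, so $U_m\not\subset E'$, and hence $U_m$ meets $E$. In the same way $U_m\not\subset E$. Therefore $\theta_r(y_j)$ is a singleton and $\theta_r(y_m)$ is a two-element set containing it. These are adjacent vertices of the hexagon. By \eqref{eq:values}, the term of $r$ has absolute value $\frac12$, and this is the only adjacent pair among its three colors. So the indices $j=j(r)$ and $m=m(r)$ are determined by $r$ alone.

The same argument applies to $r'$, and shows that $m(r')=m(r)$ and $j(r')=j'\ne j(r)$. Thus $m$ is constant on the active half-leaves, while $j$ is injective and avoids $m$. There are then at most two active half-leaves, and each contributes $\frac12$.
\end{proof}

On small scales, the new cocycle agrees with the old one.

\begin{lemma}\label{lem:local}
For all small $\epsilon$, we have $\Omega(w_r,\kappa_\epsilon)=\Omega(w_{T_r},\kappa_\epsilon)$.
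\end{lemma}

\begin{proof}
Let $N$ be the home of $r$, and let $B$ be a closed ball of radius $\epsilon$. It suffices to show that $w_r=w_{T_r}$ on $B^3$. If $B\subset N$, then all colors are singletons, and this follows from \eqref{eq:values}.

Suppose that $B\not\subset N$. By Lemma \ref{lem:tripod}, for small $\epsilon$ every $\epsilon$--ball centered in $K_\epsilon$ is contained in $N$. So $w_{T_r}$ vanishes on $B^3$, and we must show that $w_r$ does too. If $B$ misses $N$, then by (W1) it lies in a single $H_N(W)$, and $\theta_r$ is constant on $B$.

Otherwise, $B$ meets $N$ and at least one of its walls. For $y\in B$, the set $U_N(y)$ is either a point of $q(B)$, or equals $q(W)$ for a wall $W$ that meets $B$. In the second case it contains $q(B)$, by (W3). Consider three points of $B$. If at most one of them lies in $N$, then their three sets have a point in common, so their colors share an index. If at least two lie in $N$, then their three sets are contained in $q(W)$ for a single wall $W$. In that case their colors omit a common index, by Lemma \ref{lem:unlinked}(1). Either way, $w_r$ vanishes on the triple.
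\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Apply Proposition \ref{prop:smooth} to $(w_r)_{r\in Z}$. Hypothesis (1) is Lemma \ref{lem:summable}. Hypothesis (2) holds with $n_r=1$, by Lemmas \ref{lem:local} and \ref{lem:tripod}. Finally, $\ell(g_r)=\ell(A)$ for the half-leaf $A\subset M$ that corresponds to $r$.
\end{proof}

\subsection{Finding free half-leaves}
We now prove the two remaining main theorems.

\begin{proof}[Proof of Theorem \ref{thm:leaves}]
Closed orbits are dense, so each leaf of $\FF$ meets one. If $\FF$ is a foliation it is therefore taut, and it has properly embedded lifts by Novikov's theorem. If $\FF$ is a closed surface, it has properly embedded lifts because it is compact. In both cases no leaf of $\FF$ accumulates on itself.

We may assume that $c$ lies in an unstable leaf. By Lemma \ref{lem:core}, it is a core of a half-leaf $A$. If $A$ lies in a leaf that blows down to a singular leaf, then $\ell(c)\le6\vol(M)$ by \eqref{eq:prongs} and Theorem \ref{thm:singular}.

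Otherwise, $A$ is a half-leaf of a regular closed orbit $\gamma$. Let $\LL$ be the union of the leaves of $\FF$ that miss $\gamma$. This set is closed because $\gamma$ is transverse to $\FF$. We claim that $A$ is free for $\LL$. If $\gamma$ misses $\FF$, then $c\subset\LL$, and the claim follows from Lemma \ref{lem:core}.

So suppose that $\gamma$ meets $\FF$. Consider the compact annulus that runs along $A$ from $\gamma$, or its double cover, to $c$. On it, $\FF$ induces a $1$--dimensional lamination transverse to the flow. This lamination has $c$ as a leaf, and it crosses the other boundary component always in the same direction. By the Poincar\'e--Bendixson theorem, each leaf that enters from $\gamma$ spirals onto a closed leaf, which is a core of $A$. Leaves cannot cross, so all of them spiral onto the same closed leaf $c'$.

If the leaf of $\FF$ containing $c'$ met $\gamma$, it would contain one of these spirals and so would accumulate on itself. Hence $c'\subset\LL$. By Lemma \ref{lem:core}, every orbit of $A$ meets $c'$, which proves the claim. Theorem \ref{thm:free} now gives $\ell(c)=\ell(A)\le2\vol(M)$.
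\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:miss}]
Let $\Lambda$ be the union of the orbits that miss $\LL$. It is a nonempty compact invariant set, at positive distance from $\LL$. Suppose first that the blowdown of $\Lambda$ contains a singular orbit. Then $\Lambda$ contains a closed orbit lying over that singular orbit, and we conclude by \eqref{eq:prongs} and Theorem \ref{thm:singular}.

Otherwise, the blowdown is an orbit equivalence near $\Lambda$, and the leaves through $\Lambda$ are regular. We find a free half-leaf by the classical argument for boundary points \cite{NP,BL}. Let $N$ be a piece that contains a lifted orbit of $\Lambda$. Let $X\subset\orb$ be the closed set of all orbits contained in $N$. Then
\begin{equation}\label{eq:product}
\orb^u(x)\cap\orb^s(x')\subset X\qquad\text{for all }x,x'\in X.
\end{equation}
Indeed, an orbit in this intersection lies in $N$ for all large positive and negative times, so it crosses no leaf of $\wt\LL$.

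Unstable leaves are dense in $M$, so each of them contains an orbit that meets $\LL$. Hence some $x\in X$ is an endpoint of an open arc $J\subset\orb^u(x)\ssm X$. Choose points going forward to infinity along the orbit over $x$, and distinct elements $a_n\in G$ that carry these points to a convergent sequence. The limit lies over $\Lambda$, so $a_nN$ is eventually constant. After a translation we may assume that $a_nN=N$. Then the points $a_nx\in X$ converge to a regular point of $\orb$. Let $R$ be a rectangle around this point.

The flow expands unstable arcs. So for large $n$, the arc $a_nJ$ runs from $a_nx$ to the boundary of $R$, and we may assume that it always runs to the right. If the stable plaque of $a_mx$ were strictly to the right of $a_nx$, then \eqref{eq:product} would give a point of $X$ in $a_nJ$, which is impossible. So the points $a_nx$ eventually lie on a single stable leaf. Thus $\orb^s(x)$ has nontrivial stabilizer and contains a periodic point $z$. The orbit over $x$ is forward asymptotic to the orbit over $z$, so $z\in X$.

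Let $r$ be the unstable half-leaf at $z$ on the same side of $\orb^s(z)$ as $J$. Suppose that $r$ met $X$. Translating by $\Stab(r)$, we would find points of $X\cap r$ arbitrarily close to $z$. The stable leaves of these points meet $J$, which contradicts \eqref{eq:product}. So every orbit over $r$ leaves $N$, and $r$ is free. By Theorem \ref{thm:free}, the closed orbit $\omega$ corresponding to $z$ satisfies $\ell(\omega)\le2\vol(M)$.
\end{proof}

\section{Applications to the curve graph}

In this section we prove Theorem \ref{thm:curves}. The overall scheme is that of \cite{HT1}: we first move $c^{s/u}$ to curves of bounded length, and then compare those with the geometry of $M$. What is new is that Theorem \ref{thm:leaves} supplies the first step in all cases.

Let $S$ be as in the theorem. It is incompressible, and the multicurves $c^{s/u}$ are nonempty (see \cite{CLR,Fen} and \cite[Section 2.2]{HT1}). It is nonseparating, because some closed orbit crosses it and all crossings are positive. Let $\mathsf g\ge2$ be its genus. In this section, \emph{bounded} means bounded in terms of $\mathsf g$, and $\preceq$ denotes inequality up to a bounded factor. Recall that $\vol(M)$ has a universal positive lower bound.

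\subsection{Standard tools}
A \emph{Lipschitz surface} is a hyperbolic metric $\sigma$ on $S$ together with a $1$--Lipschitz map $f\colon(S,\sigma)\to M$ homotopic to the inclusion. We use the following facts.
\begin{itemize}
\item[(S1)] Each essential simple closed curve $\alpha\subset S$ is \emph{realized} by a Lipschitz surface, meaning that $\ell_\sigma(\alpha)=\ell(\alpha)$. One can take a pleated surface \cite{CEG}.
\item[(S2)] There is a bounded constant $L_0$ such that every point of $(S,\sigma)$ lies on an essential simple loop of length at most $L_0$. Also, a simple geodesic of length at least $\epsilon'$ is crossed by a simple curve whose length is bounded in terms of $\epsilon'$ and $\mathsf g$ \cite[Section 2.6]{Min2}.
\item[(S3)] By the collar lemma, $i(\alpha,\beta)\le C(L)\,\ell_\sigma(\alpha)$ whenever $\ell_\sigma(\beta)\le L$.
\item[(S4)] If $\alpha$ and $\beta$ project to $Y$, then $d_Y(\alpha,\beta)\preceq\log(2+i(\alpha,\beta))$ when $Y$ is not an annulus, including when $Y=S$. For an annulus, $d_Y(\alpha,\beta)\preceq1+i(\alpha,\beta)$. See \cite{Hem,MM}.
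\item[(S5)] After increasing $L_0$ by a bounded amount, the curves $\alpha$ with $\ell(\alpha)\le L_0$ form a quasiconvex subset of the curve graph, with bounded constant \cite[Section 3]{Min2}.
\item[(S6)] Given $\epsilon$ and $L$, there is $K_0=K_0(\epsilon,L,\mathsf g)$ with the following property. If $Y$ is a proper essential subsurface, $\ell(\alpha),\ell(\beta)\le L$, and $d_Y(\alpha,\beta)\ge K_0$, then $\ell(\partial Y)\le\epsilon$ \cite[Theorem B]{Min1}.
\end{itemize}

Distinct curves on $S$ can be homotopic in $M$, and the next lemma limits how often this happens.

\begin{lemma}\label{lem:multiplicity}
Let $C<G$ be a maximal cyclic subgroup. The number of isotopy classes of essential simple closed curves on $S$ that are conjugate into $C$ is bounded.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the tree dual to the lifts of $S$. Since $S$ is neither a fiber nor a semi-fiber, no nontrivial element of $G$ fixes a segment of $\mathcal T$ of length greater than $14\mathsf g-12$ \cite[Corollary 2.2]{DeB}. Let $\mathcal T_C$ be the set of points of $\mathcal T$ fixed by some nontrivial element of $C$. Any two such points are fixed by a common nontrivial element. So $\mathcal T_C$, if nonempty, is a subtree of bounded diameter.

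An edge of $\mathcal T_C$ is a lift $W$ of $S$. A generator of $C\cap\Stab(W)$ determines an unoriented primitive homotopy class in $S$, which depends only on the $C$--orbit of $W$. Every curve in the statement arises in this way. It therefore suffices to bound the valence of the graph $\mathcal T_C/C$.

The edges of $\mathcal T_C$ at a vertex $v$ determine primitive classes in $\partial(M\cut S)$, and these have powers that are homotopic in $M\cut S$. If two edges give the same class, then some element of $\Stab(v)$ carries one to the other and preserves the axis of $C$. Such an element lies in $C$. So it suffices to count the classes.

Every essential map of an annulus into $M\cut S$ is homotopic into the characteristic submanifold, which is a union of $I$--bundles and solid tori \cite{JS,Joh}. If one of our classes is nonperipheral in the horizontal boundary of an $I$--bundle, then there are at most two classes. Otherwise there is just one class, or all of them are boundary curves of the intersection of the characteristic submanifold with $\partial(M\cut S)$. There are at most $6\mathsf g-6$ classes of such curves.
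\end{proof}

\begin{lemma}\label{lem:count}
Let $X\subset M$ be a set that meets the image of every Lipschitz surface and is covered by $m$ balls of radius $1$. If $\ell(\alpha),\ell(\beta)\le L_0$, then $d_S(\alpha,\beta)\preceq m$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of essential simple curves on $S$ that are homotopic in $M$ to a loop of length at most $L_0$ meeting $X$. Each vertex of a geodesic from $\alpha$ to $\beta$ is within bounded distance of $\mathcal A$. Indeed, by (S5) it is close to a curve $\alpha'$ with $\ell(\alpha')\le L_0$. Realize $\alpha'$ by a Lipschitz surface, and use (S2) to choose a short simple loop through a point that maps into $X$. This loop belongs to $\mathcal A$, and it is close to $\alpha'$ by (S3) and (S4). It follows that $d_S(\alpha,\beta)\preceq|\mathcal A|$.

Each curve of $\mathcal A$ is homotopic to a loop of length at most $L_0+2$ based at the center of one of the $m$ balls. The loops of this length at a given point $x$ lie in boundedly many maximal cyclic subgroups. To see this, note that if the injectivity radius at $x$ is small enough in terms of $L_0$, then they all stay in one Margulis tube. Otherwise their number is bounded by a volume count in $\HH$. Lemma \ref{lem:multiplicity} now gives $|\mathcal A|\preceq m$.
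\end{proof}

\subsection{Proof of Theorem \ref{thm:curves}}
Let $c$ be a component of $c^s$ or $c^u$. By Theorem \ref{thm:leaves}, it is realized by a Lipschitz surface $(\sigma,f)$ with $\ell_\sigma(c)\le6\vol(M)$. By (S2)--(S4), there is a curve $\beta$ with
\begin{equation}\label{eq:near}
\ell(\beta)\le L_0\qquad\text{and}\qquad d_S(c,\beta)\preceq\log(2+\vol(M)).
\end{equation}

For (1), let $X$ be the thick part of $M$ for a fixed Margulis constant. Every Lipschitz surface meets $X$, since $\pi_1(S)$ is not cyclic. Also, $X$ is covered by $m\preceq\vol(M)$ balls of radius $1$. Combining Lemma \ref{lem:count} with \eqref{eq:near} proves (1).

For (2), let $X=\delta$. Since $\delta$ cannot be homotoped off $S$, it acts on the dual tree without a fixed point. So the two ends of a lift $\wt\delta$ go arbitrarily far from some lift $W$ of $S$, on opposite sides. A Lipschitz surface has a lift that is homotopic to $W$ by a homotopy moving points a finite distance. This lift has nonzero intersection number with $\wt\delta$. Hence $X$ meets every Lipschitz surface. It is covered by at most $\ell(\delta)+1$ balls of radius $1$, and (2) follows as before.

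For (3), suppose that $\ell(\partial Y)>\epsilon$. We may assume that both $c^s$ and $c^u$ have a component that projects to $Y$, since otherwise $d_Y(c^s,c^u)=0$ by convention. Realize such a component $c$ by a Lipschitz surface $(\sigma,f)$. Some component of $\partial Y$ has $\sigma$--length at least $\epsilon/(6\mathsf g-6)$. By (S2), it is crossed by a curve $\beta$ with $\ell_\sigma(\beta)\le L$, where $L=L(\epsilon,\mathsf g)$. Then $\beta$ projects to $Y$, and $i(c,\beta)\le6C(L)\vol(M)$ by (S3).

Doing this for both multicurves gives curves $\beta^s$ and $\beta^u$ of length at most $L$ in $M$. By (S6), $d_Y(\beta^s,\beta^u)<K_0$. Item (3) now follows from (S4) and the triangle inequality.
\qed

\section{Applications to fibered cones and foliation cones}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
In both cases we have an open rational polyhedral cone $\CC$, which is the set of classes positive on a certain family of closed orbits. In (1), the family consists of all closed orbits of the pseudo-Anosov suspension flow of the fibered cone, by Fried's theorem \cite{Fri}. In (2), it consists of the closed orbits in $M\cut S$, and $\CC$ is a foliation cone by \cite[Theorem 1.6]{HT2}. Such cones are open and rational polyhedral \cite{CC}.

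Fix a facet of $\CC$ and an integral class $\eta$ in its relative interior. It suffices to find an orbit $\omega$ of the family with $\eta(\omega)=0$ and $\ell(\omega)\le6\vol(M)$. Indeed, evaluation on $\omega$ is then positive on $\CC$ and vanishes at $\eta$, so it defines the facet. The class $\eta$ is nonnegative on the family, and it vanishes on some member $\omega_0$.

Consider (1). If $\eta=0$, take $\omega$ to be a singular orbit. One exists because the fibers have genus at least two, and it is short enough by Theorem \ref{thm:singular}. If $\eta\neq0$, then Mosher's transverse surface theorem \cite{Mos1} represents $\eta$ by a closed surface $\LL$ transverse to a blowup. All crossings are positive, so $\LL$ misses a closed orbit lying over $\omega_0$. Theorem \ref{thm:miss} gives a short closed orbit that misses $\LL$, and we let $\omega$ be the orbit to which it blows down.

Now consider (2). If $\eta=0$, let $\LL=S$. Otherwise, \cite[Theorem 1.3]{HT2} gives a depth one lamination $\LL$ that is transverse to a blowup, has $S$ as its union of compact leaves, and represents $\eta$. The homotopy classes of closed orbits in $M\cut S$ do not depend on the transverse blowup \cite[Section 4]{HT2}. Thus $\LL$ misses a closed orbit, namely one representing $\omega_0$.

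We check that $\LL$ has properly embedded lifts. A lift $\wt L$ of a noncompact leaf is properly embedded in a component of the preimage of $M\ssm S$. This component is simply connected because $S$ is incompressible, so $\wt L$ separates it. An orbit that leaves the component never returns. Hence each orbit meets $\wt L$ at most once, and so $\wt L$ meets each flow box in at most one plaque.

Theorem \ref{thm:miss} now gives a closed orbit $\omega$ that misses $\LL$ and satisfies $\ell(\omega)\le6\vol(M)$. It lies in $M\cut S$ and has $\eta(\omega)=0$, as required.
\end{proof}

\end{document}
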